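# The critical exponent for $L_p$-actions of rank one Kazhdan groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\mathrm{Sp}(n,1)$, for $2\le n\le 7$, has the fixed point property for affine isometric actions on $L_p$ if and only if $p<4n+2$, and that $F_4^{-20}$ has it if and only if $p<22$. For every $n\ge2$, the threshold for $\mathrm{Sp}(n,1)$ lies between $0.96(4n+2)$ and $4n+2$. The same statements hold for all lattices. We also obtain an endpoint theorem for measure-preserving actions and a rigidity theorem for quotients of lattices. The main tool is a nonlinear Bochner identity.

## 1. Introduction

A locally compact second countable group $G$ has property $FL_p$, where $1\le p<\infty$, if every continuous affine isometric action of $G$ on an $L_p$-space has a fixed point. If $G$ has property (T), there is a *critical exponent* $p_G\in(2,\infty]$ such that $FL_p$ holds exactly for $p<p_G$. That these $p$ form an interval is a theorem of Marrakchi and de la Salle [MS]. That $p_G>2$, and that $FL_p$ fails at a finite $p_G$, follow from an argument of Fisher and Margulis (see [BFGM, MS]).

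The problem of computing $p_G$ goes back to Gromov [Gr, §6.D₃]. For hyperbolic Kazhdan groups it has been asked whether $p_G$ is the conformal dimension of the boundary (see [B1] and the introduction of [DM]).

Simple Lie groups of higher rank have $p_G=\infty$ [BFGM]. Up to local isomorphism, the remaining noncompact simple Kazhdan Lie groups are
$$G=\mathrm{Sp}(n,1)\quad(n\ge2)\qquad\text{and}\qquad G=F_4^{-20}.$$
From now on $G$ is one of these and $X$ is its symmetric space. Put $Q=4n+2$ and $Q=22$ respectively. This is the conformal dimension of $\partial X$ [P2].

**Previous results.** Pansu [P1] proved $p_G\le Q$, and Cornulier, Tessera and Valette [CTV] obtained proper actions for $p>Q$. Czuroń and Kalantar [CK] found fixed points for all $p$ when the linear part comes from an ergodic action preserving a *finite* measure. Marrakchi and de la Salle extended this to all locally compact Kazhdan groups, and proved $p_\Gamma=p_G$ for every lattice $\Gamma<G$. For unrestricted actions, the bounds recorded in [MS] are
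$$2<p_G\le Q.$$
To our knowledge, no finite critical exponent had been computed for any Kazhdan group, and no lower bound tending to infinity with $n$ was known.

**New results.** Call $\mathrm{Sp}(n,1)$ with $2\le n\le7$, together with $F_4^{-20}$, the *sharp cases*. Put
$$p_*=\begin{cases}Q&\text{in the sharp cases},\\[2pt] \frac29\big(\sqrt{n+8}+\sqrt{10(n-1)}\big)^2&\text{for }\mathrm{Sp}(n,1),\ n\ge8.\end{cases}$$

**Theorem A.** *The group $G$ and all its lattices have $FL_p$ for $1\le p<p_*$. Consequently*
$$p_{\mathrm{Sp}(n,1)}=4n+2\quad(2\le n\le7),\qquad p_{F_4^{-20}}=22,$$
*and $0.96(4n+2)<p_{\mathrm{Sp}(n,1)}\le4n+2$ for all $n\geq 2$.*

In the sharp cases, cocompact lattices are therefore hyperbolic Kazhdan groups whose critical exponent equals their conformal dimension. For $n\ge8$ we do not determine the exact value. For example, we get $33.98<p_{\mathrm{Sp}(8,1)}\le34$.

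**Theorem B.** *Let $\Gamma$ be $G$ or a cocompact lattice in $G$. For every measure-preserving action of $\Gamma$ on a σ-finite standard measure space $\Omega$, we have $H^1(\Gamma,L_{p_*}(\Omega))=0$.*

In the sharp cases this settles the infinite-measure version of the problem studied in [CK]: $H^1(G,L_p(\Omega))$ vanishes for all measure-preserving actions if and only if $p\le Q$. Since $FL_Q$ fails, it also shows that statement (F2) below is false for $p=p_0$. This answers a question in [MS, §4].

**Theorem C.** *In the sharp cases, if $\Gamma<G$ is a cocompact lattice and $N\lhd\Gamma$ is infinite, then $p_{\Gamma/N}>Q$.*

**Corollary D.** *Let $\Gamma<G$ be a lattice, $\Lambda$ a non-elementary hyperbolic group, and $\phi:\Gamma\to\Lambda$ a homomorphism with infinite image. Then the Ahlfors regular conformal dimension of $\partial\Lambda$ is at least $p_*$. In the sharp cases, if $\Gamma$ is cocompact and $\ker\phi$ is infinite, it is strictly greater than $Q$.*

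**Method.** The geometric proof of property (T) for $G$ combines Bochner's formula with a formula of Matsushima type, as in Corlette [Co] and Mok–Siu–Yeung [MSY]. We weight both by $|\nabla u|^p$ and add a third formula, attached to the quaternionic or octonionic line through $\nabla u$. A combination of the three is a sum of squares when $u$ is $q$-harmonic, for a specific $q\le p$ (§§3–4). In §5 we turn an unbounded action into an invariant family of $q$-harmonic functions of finite $p$-energy. In §6 we integrate the identity over this family.

## 2. Results that we use

Measure spaces are standard and σ-finite. Except where other lattices are explicitly considered, $\Gamma<G$ is a torsion-free cocompact lattice with finite generating set $S$. It has property (T). We write $(\gamma f)(\omega)=f(\gamma^{-1}\omega)$. The letter $K$ denotes constants.

**(F1)** An affine isometric action on $L_p$, $1\le p<\infty$, has a fixed point if and only if its orbits are bounded [BFGM, BGM].

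**(F2)** Suppose a group has an affine isometric action on $L_{p_0}$ with unbounded orbits, and let $p>p_0$. Then it has a measure-preserving action on some $\Omega$, and there is a bounded real function $h$ on $\Omega$ such that $\gamma\mapsto\gamma h-h$ is an unbounded map into $L_p(\Omega)$ [MS, Theorem 4.3].

**(F3)** For $1<r<\infty$ there is $K_r$ such that, for every measure-preserving action of $\Gamma$ and every $f\in L_r(\Omega)$,
$$\operatorname{dist}(f,L_r(\Omega)^\Gamma)\le K_r\max_{\gamma\in S}\|\gamma f-f\|_r .$$
This follows from [BFGM, Theorem A]. Taking disjoint unions shows that the constant is independent of the action.

**(F4)** A function is *$q$-harmonic* if it is a weak solution of $\operatorname{div}(|\nabla f|^{q-2}\nabla f)=0$. For concentric balls $B\Subset B'$ in $X$ and $f$ that is $q$-harmonic on $B'$,
$$\|f\|_{C^{1,\theta}(B)}\le K\|f\|_{L_q(B')},$$
where $K$ and $\theta>0$ depend only on $X$, $q$ and the radii [Se, To]. By Schauder theory, $f$ is smooth where $\nabla f\ne0$. On $B\cap\{|\nabla f|\ge\varepsilon\}$, each derivative is bounded in terms of $\varepsilon$ and $\|f\|_{L_q(B')}$.

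## 3. Three divergence formulas

### The curvature tensor

Put $(k,m)=(3,4n-4)$ for $\mathrm{Sp}(n,1)$ and $(k,m)=(7,8)$ for $F_4^{-20}$. Then $\dim X=1+k+m$ and $Q=m+2k$. We use $R(f,g)=[\nabla_f,\nabla_g]-\nabla_{[f,g]}$ and normalize the sectional curvature to lie in $[-4,-1]$.

We need the following standard facts. The tensor $R$ is parallel. Each unit vector $\nu$ lies in a unique quaternionic or octonionic line $W=W(\nu)$, of real dimension $k+1$. The space $H=W^\perp$ is a union of lines, and in the octonionic case it is a single line. Writing $W=\mathbb R\nu\oplus Z$ orthogonally, the Jacobi operator $R_\nu=R(\cdot,\nu)\nu$ equals $-4$ on $Z$ and $-1$ on $H$. In particular, $W$ has constant curvature $-4$.

Let $\Pi$ be the orthogonal projection onto $H$, and let $e_1,\dots,e_k$ be an orthonormal basis of $Z$.

**Lemma 1.**

(a) *Components of $R$ with three arguments in one of $W,H$ and one argument in the other vanish.*

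(b) *For $w,w'\in W$ and $h\in H$, we have $R(w,h)w'=\langle w,w'\rangle h+\frac12R(w,w')h$.*

(c) *The skew-symmetric operators $J_a=\frac12R(\nu,e_a)|_H$ anticommute and satisfy $J_a^2=-1$. For $a\ne b$, we have $R(e_a,e_b)|_H=2J_aJ_b$.*

(d) *Regard $\Pi$ as a function of $\nu$. Its derivative in directions of $Z$ is zero. Its derivative $\dot\Pi(h)$ in a direction $h\in H$ is symmetric, exchanges $W$ and $H$, and satisfies $\dot\Pi(h)\nu=-h$ and $\dot\Pi(h)e_a=-J_ah$.*

*Proof.* Polarizing $R(h,w)w=-|w|^2h$ gives
$$R(h,w)w'+R(h,w')w=-2\langle w,w'\rangle h.$$
Thus $\langle R(h,w_1)w_2,w_3\rangle$ is alternating in $w_1,w_2,w_3$, so it vanishes by the Bianchi identity. The same argument works with $W$ and $H$ exchanged. This proves (a). The displayed formula and the Bianchi identity give (b).

Since $\nabla R=0$, each operator $R(f,g)$ annihilates $R$ when acting as a derivation. By (b), the operator $L=R(\nu,h)$ sends $\nu$ to $h$ and $e_a$ to $J_ah$. Applying $L$ to $R(\nu,e_a)e_a=-4\nu$ gives
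$$-h+J_a^2h+2J_a^2h=-4h.$$
So $J_a^2=-1$. This holds for every unit vector of $Z$, and polarization gives anticommutation. The derivation property also gives $[R(\nu,e_a),R(\nu,e_b)]=4R(e_a,e_b)$. This proves (c).

Finally, $e^{tL}$ preserves $R$, so $\dot\Pi(h)=[L,\Pi]$. Moving $\nu$ inside $W$ does not change $\Pi$. This proves (d). ∎

### The formulas

Let $u$ be smooth on an open subset of $X$ on which $\rho=|\nabla u|>0$. Put
$$\nu=\rho^{-1}\nabla u,\qquad A=\rho^{-1}\nabla^2u .$$
Then $\nabla\log\rho=A\nu$. Decompose the symmetric operator $A$ along $\mathbb R\nu\oplus Z\oplus H$:
$$A\nu=s\nu+v+\xi,\qquad Ae_a=\langle v,e_a\rangle\nu+Ce_a+y_a,\qquad D=\Pi A|_H .$$
Here $v\in Z$, the vectors $\xi$ and $y_a$ lie in $H$, and $C$ is a symmetric operator on $Z$. Norms of operators are Hilbert–Schmidt norms. Put
$$c=\operatorname{tr}C,\qquad d=\operatorname{tr}D,\qquad |y|^2=\sum_a|y_a|^2 .$$
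Define three vector fields, independent of the choice of the $e_a$:
$$U_H=\xi-d\nu,\qquad U_Z=v-c\nu,\qquad Y=\sum_aJ_ay_a .$$

Let $(h_i)$ be an orthonormal eigenbasis of $D$, with eigenvalues $\delta_i$. Let $P_i$ be the orthogonal projection onto $W(h_i)$, and put
$$\Theta=\sum_{i,j}\delta_i\delta_j|P_ih_j|^2 .$$
Then $\Theta\ge0$. Indeed, in the octonionic case $W(h_i)=H$, so $\Theta=d^2$. In the quaternionic case, write the $h_i$ as columns in $\mathbb H^{n-1}$. Then $|P_ih_j|=|h_i^*h_j|$, so $\Theta=\big|\sum_i\delta_ih_ih_i^*\big|^2$.

**Proposition 2.**
$$\operatorname{div}U_H=|D|^2+|y|^2-3\langle\xi,Y\rangle-d(c+d)-m,\tag{1}$$
$$\operatorname{div}U_Z=|C|^2+|y|^2+3\langle\xi,Y\rangle-c(c+d)-4k,\tag{2}$$
$$\operatorname{div}Y=|D|^2-\Theta+|y|^2-2|Y|^2-\langle\xi,Y\rangle+cd-km.\tag{3}$$

*Proof.* Let $(f_i)$ be an orthonormal frame. Put $E=\nabla\nu$, so that $Ef=Af-\langle Af,\nu\rangle\nu$. We have $(\nabla_fE)\nu-(\nabla_\nu E)f=R_\nu f$. For any field $T$ of symmetric operators, the product rule therefore gives
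$$\begin{aligned}\operatorname{div}\big(TE\nu-\operatorname{tr}(TE)\nu\big)={}&\operatorname{tr}(TE^2)-\operatorname{tr}(TE)\operatorname{tr}E+\operatorname{tr}(TR_\nu)\\&+\langle E\nu,\operatorname{div}T\rangle-\operatorname{tr}\big((\nabla_\nu T)E\big),\end{aligned}\tag{4}$$
where $\operatorname{div}T=\sum_i(\nabla_{f_i}T)f_i$.

*Proof of (1).* Take $T=\Pi$. The field in (4) is then $U_H$, and the first line of the right side is $|D|^2+|y|^2-d(c+d)-m$. Since $R$ is parallel, $\nabla_f\Pi=\dot\Pi(\Pi Af)$. Lemma 1(d) gives
$$\operatorname{div}\Pi=-\xi-Y-d\nu,\qquad \operatorname{tr}\big((\nabla_\nu\Pi)E\big)=-|\xi|^2+2\langle\xi,Y\rangle .$$
As $E\nu=v+\xi$, the second line of (4) is $-3\langle\xi,Y\rangle$.

*Proof of (2).* Taking $T=\mathrm{Id}$ gives
$$\operatorname{div}(U_H+U_Z)=|C|^2+2|y|^2+|D|^2-(c+d)^2-m-4k.\tag{5}$$
Subtract (1).

*Proof of (3).* Let $V=\sum_iR(\nu,f_i)Af_i$. By Lemma 1, the vectors $e_a$ contribute $4U_Z+2Y$ to this sum, and the vectors $h_i$ contribute $U_H+Y$. Thus
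$$V=U_H+4U_Z+3Y.\tag{6}$$

Take the divergence of $\rho^2V=\sum_iR(\nabla u,f_i)\nabla_{f_i}\nabla u$. The term containing third derivatives is
$$\sum_{i,j,l}\langle R(f_l,f_j)\nabla u,f_i\rangle\,(\nabla_{f_j}\nabla^2u)(f_l,f_i).$$
Its coefficients are skew in $j,l$, so by the Ricci identity it equals $-\sum_{j<l}|R(f_j,f_l)\nabla u|^2$. The other term is $\rho^2\sum_{i,j}\langle R(Af_j,f_i)Af_i,f_j\rangle$. Using an eigenbasis of $A$, we see that this is $\rho^2\mathcal R(A)$, where
$$\mathcal R(A)=\sum_{i,j}\langle R(f_i,f_j)Af_j,Af_i\rangle .$$

In $\sum_{j<l}|R(f_j,f_l)\nu|^2$, pairs of the types $(\nu,Z)$, $(\nu,H)$, $(Z,Z)$, $(Z,H)$, $(H,H)$ contribute $16k$, $m$, $0$, $km$, $2km$ respectively. Hence
$$\operatorname{div}V=\mathcal R(A)-2\langle V,A\nu\rangle-(16k+m+3km).\tag{7}$$

Write $A=A'+A''$, where $A'$ preserves $W$ and $H$, and $A''$ exchanges them. By Lemma 1(a), $\mathcal R(A)=\mathcal R(A')+\mathcal R(A'')$.

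In an eigenbasis of $A'$ adapted to $W\oplus H$, the quantity $\mathcal R(A')$ is a sum of sectional curvatures times products of eigenvalues. These curvatures are $-4$ within $W$, $-1$ for mixed pairs, and $-1-3|P_ih_j|^2$ within $H$. So
$$\mathcal R(A')=4\big(2|v|^2+|C|^2-2sc-c^2\big)-2(s+c)d+4|D|^2-d^2-3\Theta .$$

For $A''$, put $e_0=\nu$ and $y_0=\xi$. By Lemma 1(c),
$$M:=\sum_{a,b=0}^k\langle R(e_a,e_b)y_b,y_a\rangle=4\langle\xi,Y\rangle-2\big(|Y|^2-|y|^2\big).$$
In $\mathcal R(A'')$, the pairs in $W\times W$ contribute $M$, and so do the pairs in $H\times H$. By Lemma 1(b), each of the two mixed types contributes
$$\sum_{a,b=0}^k\langle R(e_a,y_b)e_b,y_a\rangle=|\xi|^2+|y|^2+\tfrac12M .$$
Therefore
$$\mathcal R(A'')=2|\xi|^2+8|y|^2+12\langle\xi,Y\rangle-6|Y|^2.$$

By (6), $\langle V,A\nu\rangle=|\xi|^2-ds+4|v|^2-4cs+3\langle\xi,Y\rangle$. Substituting in (7),
$$\begin{aligned}\operatorname{div}V={}&4|C|^2+4|D|^2-3\Theta+8|y|^2-6|Y|^2+6\langle\xi,Y\rangle\\&-4c^2-2cd-d^2-(16k+m+3km).\end{aligned}$$
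Subtract (1) and four times (2), then divide by $3$. By (6), this gives (3). ∎

## 4. A sum of squares

In the sharp cases, put
$$\alpha=\frac{k(m+8k-4)}{5m+4k},\qquad\beta=\frac{m(m-k+1)}{5m+4k},\qquad\lambda=1 .$$
For $\mathrm{Sp}(n,1)$ with $n\ge8$, put
$$\alpha=1,\qquad\beta=\tfrac23(n-1),\qquad\lambda=\sqrt{(2n+16)/p_*}.$$
Let $\sigma=\alpha+\beta$. Direct substitution gives
$$\begin{gathered}4k\beta=(k-\alpha)m,\qquad k(\sigma+2k-1)=\alpha p_*\lambda^2,\\ k(3\alpha-3\beta+p_*-1)=2\alpha p_*\lambda .\end{gathered}\tag{8}$$
For $n\ge8$, the last equation is equivalent to $(3\sqrt{p_*}-\sqrt{2n+16})^2=20(n-1)$, which holds by the definition of $p_*$. In that range $(n+8)(n-1)\ge(n+2)^2$, so
$$p_*\ge\tfrac29\big(11n-2+2\sqrt{10}\,(n+2)\big)>0.96(4n+2).\tag{9}$$

In all cases,
$$\alpha\ge1,\qquad\beta>0,\qquad0<\alpha\lambda<k,\qquad1<\sigma<p_*-1.\tag{10}$$
For $n\ge8$ this follows from (9). In the sharp cases, $0<\beta<m/4$, so $\alpha<k$ by (8) and $\sigma<Q-1$. The inequality $\alpha\ge1$ is equivalent to $(5-k)m\le8k(k-1)$. This holds for $k=7$, and for $k=3$ it says exactly that $n\le7$. It is the only source of the restriction on $n$.

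From now on, fix
$$q=1+\frac{p_*\sigma}{\sigma+1},\qquad U=\alpha U_H+\beta U_Z-Y,\qquad\zeta=Y/k .$$
By (10), $2<q<p_*$.

**Proposition 3.** *If $u$ is $q$-harmonic, then on $\{\rho>0\}$ we have $\operatorname{div}(\rho^{p_*}U)=\rho^{p_*}\mathcal E$, where*
$$\begin{aligned}\mathcal E={}&(\alpha-1)|D|^2+\Theta+\beta|C|^2+\beta p_*|v|^2+\frac{\alpha d^2+\beta c^2}{\sigma}\\&+(\sigma-1)\sum_{a=1}^k|J_ay_a-\zeta|^2+\alpha p_*|\xi-\lambda\zeta|^2 .\end{aligned}$$
*In particular $\mathcal E\ge0$. At a point where $\mathcal E=0$,*
$$s=c=d=0,\quad v=0,\quad C=0,\quad J_ay_a=\zeta\ \text{ for all }a,\quad\xi=\lambda\zeta.\tag{11}$$

*Proof.* We compute $\operatorname{div}U+p_*\langle U,A\nu\rangle$ using Proposition 2 and
$$\langle U,A\nu\rangle=\alpha(|\xi|^2-ds)+\beta(|v|^2-cs)-\langle\xi,Y\rangle.\tag{12}$$
The constant term is $km-\alpha m-4k\beta=0$. The terms in $|D|^2$, $\Theta$, $|C|^2$ and $|v|^2$ are as stated.

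The $q$-harmonic equation reads $(q-1)s+c+d=0$. By the choice of $q$, this gives $c+d+p_*s=-(c+d)/\sigma$. The terms in $s,c,d$ are therefore
$$-(\alpha d+\beta c)(c+d+p_*s)-cd=\frac{\alpha d^2+\beta c^2}{\sigma}.$$

The remaining terms are
$$(\sigma-1)|y|^2+2|Y|^2-(3\alpha-3\beta+p_*-1)\langle\xi,Y\rangle+\alpha p_*|\xi|^2 .$$
Substitute $Y=k\zeta$ and $|y|^2=k|\zeta|^2+\sum_a|J_ay_a-\zeta|^2$, and use (8). This gives the last two terms of $\mathcal E$. The final assertions follow from (10), from $\Theta\ge0$, and from the $q$-harmonic equation. ∎

## 5. From cocycles to $q$-harmonic functions

We first reduce to cocycles of the form $\gamma h-h$ with $h$ bounded. The skew product is adapted from [MS].

**Lemma 4.** *Let $1<p<\infty$. Suppose a measure-preserving action of $\Gamma$ has an unbounded cocycle $b:\Gamma\to L_p(\Omega)$. Then some measure-preserving action of $\Gamma$ has a bounded real function $h$ such that $\gamma\mapsto\gamma h-h$ is an unbounded map into $L_p$.*

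*Proof.* We may assume that $b$ is real-valued. For $\varepsilon>0$, let $\Gamma$ act on $\Omega\times\mathbb R/2\pi\mathbb Z$ by
$$\gamma^{-1}(\omega,t)=(\gamma^{-1}\omega,\ t+\varepsilon b(\gamma)(\omega)),$$
and put $h(\omega,t)=\sin t$. By dominated convergence, $\varepsilon^{-1}\|\gamma h-h\|_p\to\|\cos\|_p\|b(\gamma)\|_p$ as $\varepsilon\to0$.

If the cocycle $\gamma h-h$ were bounded for every $\varepsilon$, then (F1) and (F3) would give
$$\|\gamma h-h\|_p\le2K_p\max_{\gamma'\in S}\|\gamma'h-h\|_p.$$
Dividing by $\varepsilon$ and letting $\varepsilon\to0$ would show that $b$ is bounded. ∎

Fix a relatively compact Borel fundamental domain $F\subset X$ for $\Gamma$. Fix $0\le\chi\in C_c^\infty(X)$ with $\sum_\gamma\chi(\gamma^{-1}x)=1$. Let $B_j$ be the ball of radius $j$ about a base point $o$.

For a measure-preserving action on $(\Omega,\mu)$, let $\mathcal M=\Gamma\backslash(X\times\Omega)$, identified as a measure space with $F\times\Omega$. Functions on $\mathcal M$ are $\Gamma$-invariant functions on $X\times\Omega$. We write $f_\omega=f(\cdot,\omega)$, and all derivatives are taken along $X$. For $f\ge0$,
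$$\int_{B_j\times\Omega}f\le n_j\int_{\mathcal M}f,\tag{13}$$
where $n_j$ is the number of translates of $F$ meeting $B_j$.

**Proposition 5.** *Let $p\ge q$. Let $\Gamma$ act on $(\Omega,\mu)$ preserving $\mu$, with a normal subgroup $N$ acting trivially. Suppose $|h|\le1$ and $\gamma\mapsto\gamma h-h$ is an unbounded map into $L_p(\Omega)$.*

*Then there are a measure-preserving action on a space $\Omega'$ and a measurable function $u:\mathcal M'=\Gamma\backslash(X\times\Omega')\to[-1,1]$ such that every $u_\omega$ is $q$-harmonic and $N$-invariant, and*
$$0<\int_{\mathcal M'}|\nabla u|^p<\infty .$$

*Proof.* **Step 1: a Poincaré inequality.** On any invariant set of finite measure, $h$ belongs to $L_p$. By (F3), the restriction of $\gamma h-h$ to such a set has norm at most $2K_p\max_{\gamma'\in S}\|\gamma'h-h\|_p$. The same bound holds on countable unions of such sets. Remove a union that is maximal modulo null sets. The cocycle remains unbounded, and now $L_q(\Omega)^\Gamma=0$.

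Let $W^{1,q}(\mathcal M)$ be the reflexive Banach space of functions $f$ such that $f_\omega\in W^{1,q}_{\rm loc}(X)$ for almost every $\omega$ and $f,|\nabla f|\in L_q(\mathcal M)$. Let $\bar f(\omega)$ be the mean of $f_\omega$ over $F$. Then $(\gamma\bar f)(\omega)$ is its mean over $\gamma F$.

The Poincaré inequality on a ball containing $F\cup SF$, together with (13), bounds both $\|f-\bar f\|_{L_q(F\times\Omega)}$ and $\max_{\gamma\in S}\|\gamma\bar f-\bar f\|_q$ by $K\|\nabla f\|_q$. By (F3),
$$\|f\|_q\le K\|\nabla f\|_q\qquad\text{for all }f\in W^{1,q}(\mathcal M).\tag{14}$$

**Step 2: Dirichlet problems.** Define a function on $\mathcal M$ by
$$u_0(x,\omega)=\sum_\gamma\chi(\gamma^{-1}x)\,h(\gamma^{-1}\omega).$$
Then $|u_0|\le1$. Since $u_0-h=\sum_\gamma\chi(\gamma^{-1}x)(\gamma h-h)$, both $u_0-h$ and $\nabla u_0$ lie in $L_p(F\times\Omega)$.

Choose sets $\Omega_j\uparrow\Omega$ of finite measure. Let $\mathcal M_j$ be the image of $B_j\times\Omega_j$ in $\mathcal M$; it has finite measure. Let $\mathcal W_j\subset W^{1,q}(\mathcal M)$ be the closed subspace of functions vanishing off $\mathcal M_j$.

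By (14), the convex functional $\int_{\mathcal M_j}|\nabla(u_0+\varphi)|^q$ is coercive on $\mathcal W_j$. Let $\varphi_j$ be a minimizer and put $u_j=u_0+\varphi_j$. Truncation does not increase the functional, so we may assume $|u_j|\le1$. The Euler–Lagrange equation is
$$\int_{\mathcal M}|\nabla u_j|^{q-2}\langle\nabla u_j,\nabla\psi\rangle=0\qquad(\psi\in\mathcal W_j).$$
Take for $\psi$ the sum of the $\Gamma$-translates of $\eta(x)1_I(\omega)$, with $\eta\in C_c^\infty(B_j)$ and $I\subset\Omega_j$. This shows that $u_{j,\omega}$ is $q$-harmonic on $B_j$ for almost every $\omega\in\Omega_j$.

Next take $\psi=|\varphi_j|^{p-q}\varphi_j$, which is allowed because $\varphi_j$ is bounded. Hölder's inequality gives
$$\int|\varphi_j|^{p-q}|\nabla u_j|^q\le\int|\varphi_j|^{p-q}|\nabla u_0|^q\le\|\varphi_j\|_p^{p-q}\|\nabla u_0\|_p^q .$$
Applying (14) to $|\varphi_j|^{p/q}$, we get
$$\|\varphi_j\|_p^p\le K\int|\varphi_j|^{p-q}|\nabla\varphi_j|^q\le2^qK\|\varphi_j\|_p^{p-q}\|\nabla u_0\|_p^q .$$
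Hence
$$\sup_j\|u_j-h\|_{L_p(F\times\Omega)}<\infty.\tag{15}$$

**Step 3: the limit.** Let $\mathcal B$ be the set of $N$-invariant elements of the real unit ball of $L_\infty(X)$, with the weak* topology. It is a compact metrizable $\Gamma$-space. By (F4), the subset $\mathcal B_i$ of functions that are $q$-harmonic on $B_i$ is closed. On $\mathcal B_\infty=\bigcap_i\mathcal B_i$, the topology is that of $C^1_{\rm loc}$ convergence.

Use weak* compactness in the dual of $L_1(\Omega;C(\mathcal B))$. After passing to a subsequence, we obtain a measure $\mu'$ on $\Omega\times\mathcal B$, projecting to $\mu$, such that
$$\int\Phi(\omega,u_{j,\omega})\,d\mu\longrightarrow\int\Phi\,d\mu'\qquad\text{for all }\Phi\in L_1(\Omega;C(\mathcal B)).$$
The maps $\omega\mapsto u_{j,\omega}$ are equivariant, so $\mu'$ is $\Gamma$-invariant. Taking $\Phi(\omega,f)=1_{\Omega_i}(\omega)\operatorname{dist}(f,\mathcal B_i)$ for each $i$ shows that $\mu'$ is carried by $\Omega'=\Omega\times\mathcal B_\infty$. Define $u(x,(\omega,f))=f(x)$.

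The function $(\omega,f)\mapsto\|f-h(\omega)\|^p_{L_p(F)}$ is the increasing limit of the admissible test functions
$$1_{\Omega_i}(\omega)\max_{l\le i}\Big|\int_F(f-h(\omega))g_l\Big|^p,$$
where $(g_l)$ is dense in the unit ball of $L_{p/(p-1)}(F)$. So (15) gives $u-h\in L_p(F\times\Omega')$.

Since $u$ is invariant and $\gamma h-h\in L_p$ for all $\gamma$, it follows that $u-h\in L_p(B\times\Omega')$ for every ball $B$. Applying (F4) to the $q$-harmonic functions $f-h(\omega)$ gives $\nabla u\in L_p(\mathcal M')$.

Finally, suppose $\nabla u=0$ almost everywhere. Then $u$ is an invariant function on $\Omega'$ with $u-h\in L_p(\Omega')$. This gives $\|\gamma h-h\|_p\le2\|u-h\|_p$ for all $\gamma$, contrary to the hypothesis. ∎

We now justify integration by parts. All integrals below are over $\{\rho>0\}\subset\mathcal M'$ unless another domain is indicated.

**Lemma 6.** *Let $u$ be as in Proposition 5, and let $r\ge p$. Then*
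$$\int\rho^r|A|^2\le(m+4k)\int\rho^r<\infty.\tag{16}$$
*Moreover, for every linear combination $T$ of $U_H$, $U_Z$ and $Y$,*
$$\int\rho^r\big(\operatorname{div}T+r\langle T,A\nu\rangle\big)=0.\tag{17}$$

*Proof.* By (F4), $\rho$ is bounded, so $\int\rho^r<\infty$. Let $\eta$ be a smooth nondecreasing function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$.

The field $T_\varepsilon=\eta(\rho/\varepsilon)\rho^rT$, extended by zero, is smooth along $X$. By (F4), both it and its divergence are bounded. They vanish off $\{\rho\ge\varepsilon\}$, which has finite measure. Hence
$$\int_{\mathcal M'}\operatorname{div}T_\varepsilon=\int_{X\times\Omega'}\chi\operatorname{div}T_\varepsilon=-\int_{X\times\Omega'}\langle\nabla\chi,T_\varepsilon\rangle=0.$$
The last equality holds because $T_\varepsilon$ is invariant and the translates of $\chi$ sum to $1$. Thus
$$\int\rho^r\Big[\eta(\rho/\varepsilon)\big(\operatorname{div}T+r\langle T,A\nu\rangle\big)+\frac\rho\varepsilon\,\eta'(\rho/\varepsilon)\langle T,A\nu\rangle\Big]=0.\tag{18}$$

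First take $T=U_H+U_Z$. The $q$-harmonic equation gives
$$\langle T,A\nu\rangle=|v|^2+|\xi|^2+(q-1)s^2\ge0.$$
By (5), and since $r\ge q>2$,
$$\begin{aligned}\operatorname{div}T+r\langle T,A\nu\rangle&=|C|^2+2|y|^2+|D|^2+r(|v|^2+|\xi|^2)\\&\quad+(q-1)(r-q+1)s^2-(m+4k)\\&\ge|A|^2-(m+4k).\end{aligned}$$
Letting $\varepsilon\to0$ in (18) proves (16).

For general $T$, both $|\operatorname{div}T|$ and $|\langle T,A\nu\rangle|$ are at most $K(1+|A|^2)$. The factor $(\rho/\varepsilon)\eta'(\rho/\varepsilon)$ is uniformly bounded and tends to $0$ pointwise. So (17) follows from (16), (18) and dominated convergence. ∎

## 6. Proofs of the main results

### Proof of Theorem B

A cocycle that is bounded on a cocompact subgroup is bounded. By (F1), it therefore suffices to treat a torsion-free cocompact lattice $\Gamma$.

Suppose there is an unbounded cocycle. Lemma 4 and Proposition 5, with $p=p_*$, give a family $u$ of $q$-harmonic functions with $0<\int\rho^{p_*}<\infty$. We apply (17) three times.

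With $T=U$ and $r=p_*$, we get $\int\rho^{p_*}\mathcal E=0$. By Proposition 3, $\mathcal E=0$ and (11) holds almost everywhere on $\{\rho>0\}$.

With $T=U$ and $r=p_*+1$, we then get $\int\rho^{p_*+1}\langle U,A\nu\rangle=0$. By (11) and (12),
$$\langle U,A\nu\rangle=\lambda(\alpha\lambda-k)|\zeta|^2.$$
Since $0<\alpha\lambda<k$, we have $\zeta=0$ almost everywhere. Hence $\xi=y_a=0$ almost everywhere.

With $T=U_Z$ and $r=p_*$, formula (2) now gives $-4k\int\rho^{p_*}=0$. This is a contradiction. ∎

### Proof of Theorem A

Suppose $G$ fails $FL_{p_0}$ for some $1\le p_0<p_*$. By (F1), a cocompact lattice acts on $L_{p_0}$ with unbounded orbits. Then (F2), with $p=p_*$, contradicts Theorem B. So $p_G\ge p_*$.

Every lattice has the same critical exponent as $G$ by [MS]. The upper bound $p_G\le Q$ is in [P1, CTV], and the numerical lower bound is (9). ∎

### Proof of Theorem C

We first describe the equality case of Proposition 3.

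**Lemma 7.** *In the sharp cases, let $f$ be a nonconstant $q$-harmonic function on $X$ with $\mathcal E=0$ on $\{\nabla f\ne0\}$. Then $\nabla f$ vanishes nowhere, and $-\log|\nabla f|$ is a Busemann function up to an additive constant.*

*Proof.* Let $\rho=|\nabla f|$. Here $\lambda=1$, so on the open set $\{\rho>0\}$ the relations (11) give
$$U_Z=0,\qquad U_H=\xi=\nabla\log\rho,\qquad Y=k\xi,\qquad|y|^2=k|\xi|^2 .$$
Formula (2) becomes $0=4k|\xi|^2-4k$. Thus $|\nabla\log\rho|=1$. In particular, $\rho$ cannot reach zero along a path of finite length, so $\rho>0$ on all of $X$.

Formulas (1) and (3) become
$$\operatorname{div}\xi=|D|^2-Q,\qquad k\operatorname{div}\xi=|D|^2-\Theta-kQ .$$
So $(k-1)|D|^2+\Theta=0$. Hence $D=0$ and $\Delta\log\rho=-Q$. It follows that $\rho^Q$ is a positive harmonic function with $|\nabla\rho^Q|=Q\rho^Q$.

By the Poisson representation of positive harmonic functions,
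$$\rho^Q=\int_{\partial X}e^{-Qb_z}\,d\tau(z),$$
where $\tau$ is a finite positive measure and $b_z$ is the Busemann function of $z$ vanishing at $o$. The gradient equality at $o$ forces the unit vectors $\nabla b_z(o)$ to agree for $\tau$-almost every $z$. So $\tau$ is a point mass. ∎

To prove Theorem C, suppose $p_{\Gamma/N}\le Q$. Then $\Gamma/N$ has an unbounded action on $L_{p_0}$ for every $p_0>Q$. This passes to subgroups of finite index, so we may assume that $\Gamma$ is torsion-free.

For each $p\in(Q,Q+1)$, apply (F2) to $\Gamma/N$ and then Proposition 5. We obtain a family $u$ of $N$-invariant $q$-harmonic functions with $0<\int\rho^p<\infty$. The exponent $q$ does not depend on $p$. By Proposition 3 and Lemma 6,
$$\int\rho^p\mathcal E=-(p-Q)\int\rho^p\langle U,A\nu\rangle\le K(p-Q)\int\rho^p,$$
with $K$ independent of $p$.

Set $\mathcal E=0$ where $\rho=0$, and define
$$\Psi(\omega)=\sum_{j\ge1}\frac1{2^jn_j}\int_{B_j}\rho_\omega^p\Big(1+\frac{\mathcal E_\omega}{p-Q}\Big).$$
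By (13), $\int_{\Omega'}\Psi\le(1+K)\int_{\Omega'}\int_F\rho_\omega^p$. So there is an $\omega$ with $\int_F\rho_\omega^p>0$ and $\Psi(\omega)\le(2+K)\int_F\rho_\omega^p$. Put
$$f_p=\frac{u_\omega-u_\omega(o)}{\|\rho_\omega\|_{L_p(F)}} .$$
This function is $N$-invariant and $q$-harmonic. With constants $K'_j$ independent of $p$, it satisfies
$$\int_F|\nabla f_p|^p=1,\qquad\int_{B_j}|\nabla f_p|^p\le K'_j,\qquad\int_{B_j}|\nabla f_p|^p\,\mathcal E(f_p)\le K'_j(p-Q).$$

By the Poincaré inequality on balls and (F4), the $f_p$ converge in $C^1_{\rm loc}$ along some sequence $p\downarrow Q$. The limit $f$ is $N$-invariant and $q$-harmonic. It is nonconstant because $\int_F|\nabla f|^Q=1$. By (F4), the convergence is in $C^2_{\rm loc}$ on $\{\nabla f\ne0\}$, so $\mathcal E(f)=0$ there.

By Lemma 7, $N$ preserves a Busemann function. But every nontrivial element of a torsion-free cocompact lattice is a hyperbolic isometry. It fixes only two boundary points, and it shifts their Busemann functions by nonzero constants. So $N$ is trivial, a contradiction. ∎

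### Proof of Corollary D

Bourdon [B2] proved that $\Lambda$ has a proper affine isometric action on an $\ell_p$-space for every $p>\operatorname{Confdim}\partial\Lambda$. The infinite subgroup $\phi(\Gamma)$ has unbounded orbits in these actions. Hence
$$p_\Gamma\le p_{\Gamma/\ker\phi}\le\operatorname{Confdim}\partial\Lambda .$$
Now apply Theorems A and C. ∎

## References

[BFGM] U. Bader, A. Furman, T. Gelander, N. Monod, *Property (T) and rigidity for actions on Banach spaces*, Acta Math. 198 (2007).

[BGM] U. Bader, T. Gelander, N. Monod, *A fixed point theorem for $L^1$ spaces*, Invent. Math. 189 (2012).

[B1] M. Bourdon, *Un théorème de point fixe sur les espaces $L^p$*, Publ. Mat. 56 (2012).

[B2] M. Bourdon, *Cohomologie et actions isométriques propres sur les espaces $L_p$*, in Geometry, Topology, and Dynamics in Negative Curvature, Cambridge Univ. Press, 2016.

[Co] K. Corlette, *Archimedean superrigidity and hyperbolic geometry*, Ann. of Math. 135 (1992).

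[CTV] Y. de Cornulier, R. Tessera, A. Valette, *Isometric group actions on Banach spaces and representations vanishing at infinity*, Transform. Groups 13 (2008).

[CK] A. Czuroń, M. Kalantar, *On fixed point property for $L_p$-representations of Kazhdan groups*, arXiv preprint, July 2020.

[DM] C. Druţu, J. M. Mackay, *Random groups, random graphs and eigenvalues of $p$-Laplacians*, arXiv:1607.04130.

[Gr] M. Gromov, *Asymptotic invariants of infinite groups*, in Geometric Group Theory, Vol. 2, Cambridge Univ. Press, 1993.

[MS] A. Marrakchi, M. de la Salle, *Isometric actions on $L_p$-spaces: dependence on the value of $p$*, Compos. Math. 159 (2023). Numbering as in arXiv:2001.02490.

[MSY] N. Mok, Y.-T. Siu, S.-K. Yeung, *Geometric superrigidity*, Invent. Math. 113 (1993).

[P1] P. Pansu, *Cohomologie $L^p$ des variétés à courbure négative, cas du degré 1*, Rend. Sem. Mat. Univ. Politec. Torino, special issue (1989).

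[P2] P. Pansu, *Dimension conforme et sphère à l'infini des variétés à courbure négative*, Ann. Acad. Sci. Fenn. Ser. A I Math. 14 (1989).

[Se] J. Serrin, *Local behavior of solutions of quasi-linear equations*, Acta Math. 111 (1964).

[To] P. Tolksdorf, *Regularity for a more general class of quasilinear elliptic equations*, J. Differential Equations 51 (1984).
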